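\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{algorithm,algorithmic}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{fact}{Fact}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\tO}{\widetilde O}
\newcommand{\hG}{\widehat\Gamma}
\newcommand{\one}{\mathbf 1}
\newcommand{\ip}[1]{\langle #1\rangle}
\allowdisplaybreaks

\title{Graph Matching with Almost Linearly Many Queries}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Graph matching seeks a vertex correspondence under which two graphs disagree on as few edges as possible. We study how many adjacency entries of two unknown $n$-vertex graphs must be read to solve this problem up to $\epsilon n^2$ edges, with no assumption on the graphs. We first show that $n\cdot\mathrm{poly}(\epsilon^{-1}\log n)$ non-adaptive queries distinguish isomorphic graphs from graphs that are $\epsilon$-far from isomorphic. This improves the bound $n\cdot 2^{\tO(\sqrt{\log n})}$ of Onak and Sun, and meets the $\Omega(n)$ lower bound of Fischer and Matsliah up to logarithmic factors. We then prove our main result: for all fixed $\epsilon,\gamma>0$, with $O(n^{1+\gamma})$ queries one can estimate the edit distance of two unknown graphs within $\epsilon n^2$, and find a matching within $\epsilon n^2$ of optimal. Hence the query exponent of tolerant isomorphism testing equals $1$. To our knowledge, the best previous bound was $\tO(n^{3/2})$, and a nearly linear bound was available only when one graph is known in advance. Both algorithms count witnesses among seeds that are almost all incorrect, and use paths of length two through the seeds to limit the effect of the incorrect ones.
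\end{abstract}

\section{Introduction}

Given two graphs on $n$ vertices, graph matching asks for a bijection between their vertex sets that minimizes the number of edge disagreements. The minimum is the \emph{edit distance} of the two graphs. The problem contains graph isomorphism and is a special case of the quadratic assignment problem. For worst-case dense graphs, a standard goal is an additive error of $\epsilon n^2$. Arora, Frieze and Kaplan \cite{AFK} achieve it in time $n^{O(\epsilon^{-2}\log n)}$, and Dahan, Grohe, Neuen and Novotn\'y \cite{DGNN} achieve it in polynomial time for bounded VC dimension. Here we ask how much of the two graphs has to be \emph{read}. We work in the dense graph model \cite{GGR}, where a query reveals one entry of one adjacency matrix.

Earlier results concern two versions of this question. The first is \emph{isomorphism testing}, in which the graphs are promised to be either isomorphic or at edit distance at least $\epsilon n^2$. For fixed small $\epsilon$, Fischer and Matsliah \cite{FM} determine its query complexity up to logarithmic factors when one graph is known, and also when only one-sided error is allowed. In the remaining case of two unknown graphs and two-sided error, they prove a lower bound of $\Omega(n)$ and an upper bound of $\tO(n^{5/4})$. Onak and Sun \cite{OS} reduce the upper bound to
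\begin{equation}\label{eq:OS}
n\cdot 2^{\tO(\sqrt{\log n})}.
\end{equation}

The second version is \emph{distance estimation}, also called tolerant testing, in which there is no promise and the edit distance must be estimated within $\epsilon n^2$. This is the relevant version when the graphs are noisy copies of each other. Chakraborty, Ghosh, Mishra and Sen \cite{CGMS} show that $\tO(n)$ queries suffice if one graph is known. For two unknown graphs, the best bound that we know of is
\begin{equation}\label{eq:union}
\tO(n^{3/2}),
\end{equation}
which follows by sampling the entries of both matrices at rate $\tO(n^{-1/2})$ and taking a union bound over all $n!$ bijections. The testers of \cite{FM,OS} do not cover this version, since they rely on corresponding vertices having identical neighborhoods. Thus the exponent for distance estimation has remained open between $1$ and $3/2$.

In this paper we close the first gap up to logarithmic factors and determine the exponent in the second. Table~\ref{tab} compares the bounds.
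\begin{itemize}
\item For isomorphism testing, we replace the superpolylogarithmic factor in \eqref{eq:OS} by $\log^8 n$. The tester is non-adaptive, and its query complexity is polynomial in $1/\epsilon$.
\item For distance estimation, we improve \eqref{eq:union} to $n^{1+o(1)}$. The algorithm in fact learns the cost of \emph{every} bijection within $\epsilon n^2$, and it accepts weighted and directed graphs.
\end{itemize}

\begin{table}[ht]
\centering
\begin{tabular}{lccc}
\hline
Two unknown graphs & Lower bound \cite{FM} & Previous upper bound & This paper\\
\hline
Isomorphism testing & $\Omega(n)$ & $n\cdot2^{\tO(\sqrt{\log n})}$ \cite{OS} & $O(n\log^8 n)$\\
Distance estimation & $\Omega(n)$ & $\tO(n^{3/2})$ & $n^{1+o(1)}$\\
\hline
\end{tabular}
\caption{Query complexity for a fixed, sufficiently small $\epsilon$.}\label{tab}
\end{table}

\subsection{Key Ideas and Analysis Techniques}

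Our approach has parallels with the work of Yu, Xu and Lin \cite{YXL} on correlated random graphs. They score a vertex pair by counting its witnesses among given seeds, that is, among pre-matched vertex pairs. They show that these counts remain useful when almost all seeds are incorrect, and that counting along paths of length two extracts information that single edges miss. We use related counts for worst-case graphs, where no seeds are given.

As in \cite{FM}, we create seeds by drawing pools of $\tO(\sqrt n)$ vertices from each graph. Only about a $1/n$ fraction of the pairs across two pools are correct. We consider all short lists of such pairs and never learn which lists are correct. Computing all witness scores of one list takes at least $n$ queries, so the lists must be compared on a sample of about $\sqrt n$ vertices. The difficulty is that such a sample sees only the \emph{number} of high-scoring pairs. It cannot tell a perfect matching from $n$ pairs crowded on a small set of vertices.

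To rule out crowding, we count the paths of length two that join two vertices of the same graph through a seed. (In \cite{YXL} the seed is the end of such a path; here it is the middle.) For a correct random list these counts reflect the codegrees, and all codegrees can be estimated with $\tO(n)$ queries. Learning such vertex similarities first, and using them to interpret collisions between small samples, is the central idea of \cite{OS}. For isomorphism testing, our new step is to pass the witness scores through a positive semidefinite kernel with Sinkhorn weights \cite{Sink}. The 2-hop counts then bound the operator norm of the score matrix by nearly $1$, whether or not the seeds are correct. A nonnegative matrix with such a norm and total mass near $n$ is close to a fractional perfect matching.

For distance estimation, a true pair may score no higher than polynomially many fake pairs, and two more steps are needed. First, we transform the two matrices by an energy argument in the style of weak regularity \cite{FK}, so that no vector correlates with many rows. The 2-hop counts then bound the \emph{degrees} of the graph of high-scoring pairs. This yields a fractional matching whose objective value is at least $n^{-\gamma}$, for an arbitrarily small $\gamma$. Second, we show that so weak a guarantee is enough. The objective is bilinear in the two matrices, and so it can be learned from few counterexamples by maximizing von Neumann entropy. This learning principle is borrowed from online matrix prediction \cite{HKS} and online learning of quantum states \cite{ACHKN}.

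\section{Model}\label{sec:model}

An algorithm may query the entries of two unknown matrices $A,B\in[-1,1]^{n\times n}$. We count queries only and do not restrict running time. The objective value of a permutation $\pi$ of $[n]$ is
\[
f(\pi)=\frac1{n^2}\sum_{x,i\in[n]}A(x,i)\,B(\pi(x),\pi(i)).
\]
For simple graphs $G_1,G_2$ on $[n]$, we let $A,B$ have entry $1$ on edges and $-1$ elsewhere. Their edit distance divided by $n^2$ is then
\[
\dist(G_1,G_2)=\tfrac14\bigl(1-\max_\pi f(\pi)\bigr).
\]
An algorithm is \emph{non-adaptive} if its queries do not depend on the answers.

We also need \emph{arrays}, by which we mean matrices whose entries lie in a Euclidean space. An array is \emph{$K$-bounded} if all its entries have norm at most $K$. Inner products of rows and of arrays are always averages. Thus, for $m\times l$ arrays $\alpha,\beta$ with rows $\alpha_x,\beta_y$,
\[
\ip{\alpha_x,\beta_y}=\frac1l\sum_{i}\ip{\alpha(x,i),\beta(y,i)},\qquad
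\ip{\alpha,\beta}=\frac1m\sum_x\ip{\alpha_x,\beta_x},\qquad
\Gamma_\alpha(x,x')=\ip{\alpha_x,\alpha_{x'}}.
\]

A real $m\times m'$ matrix $F$ is \emph{$K$-balanced} if its absolute row sums are at most $K$ and its absolute column sums are at most $Km/m'$. It is \emph{balanced} if this holds with $K=1$. The constants multiply under matrix products. The adjoint $F^*=(m'/m)F^\top$ of a $K$-balanced matrix is $K$-balanced, and $\ip{F\alpha,\beta}=\ip{\alpha,F^*\beta}$. A balanced square matrix is a signed fractional matching and has operator norm at most $1$.

For an $m\times l$ array $\alpha$, an $m'\times l$ array $\beta$, and matrices $P$ and $Q$ of sizes $m\times m'$ and $l\times l$, define
\begin{equation}\label{eq:value}
\begin{gathered}
W_Q(x,y)=\frac1l\sum_{i,j}Q(i,j)\ip{\alpha(x,i),\beta(y,j)},\\
[\alpha,\beta]_{P,Q}=\ip{\alpha,P\beta Q^\top}=\frac1m\sum_{x,y}P(x,y)W_Q(x,y).
\end{gathered}
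\end{equation}
If $\Pi$ is the permutation matrix of $\pi$, then $f(\pi)=[A,B]_{\Pi,\Pi}$. When $m=m'$, we have $[\alpha,\beta]_{P,Q}=[\alpha^\top,\beta^\top]_{Q,P}$.

\paragraph{Notation}
Logarithms are natural, and $\tO$ hides powers of $\log n$. For a matrix, $\|\cdot\|$ is the operator norm and $\|\cdot\|_{\mathrm{tr}}$ is the trace norm. The \emph{mass} of a nonnegative matrix is the sum of its entries. To draw a set \emph{at rate $q$} is to include each element independently with probability $\min\{q,1\}$. Separate draws are independent.

\section{Algorithm Description}\label{sec:alg}

\paragraph{Seeds and witnesses.}
Let $\alpha,\beta$ be $m\times l$ arrays. A \emph{seed list} is a sequence $\tau=((i_t,j_t,\chi_t))_{t\le k}$, where $i_t,j_t\in[l]$ are columns and $\chi_t\in\{\pm1\}$. Its 1-hop witness scores and its 2-hop counts are
\[
W_\tau(x,y)=\frac1k\sum_t\chi_t\ip{\alpha(x,i_t),\beta(y,j_t)},\qquad
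\Gamma_{\alpha,\tau}(x,x')=\frac1k\sum_t\ip{\alpha(x,i_t),\alpha(x',i_t)},
\]
and $\Gamma_{\beta,\tau}$ is defined in the same way from the columns $j_t$ of $\beta$.

Suppose that we have estimates $\hG_\alpha,\hG_\beta$ of $\Gamma_\alpha,\Gamma_\beta$, and an accuracy $\xi$. Two distinct rows $x,x'$ of $\alpha$ are in \emph{conflict} for $\tau$ if
\[
|\Gamma_{\alpha,\tau}(x,x')-\hG_\alpha(x,x')|>2\xi,
\]
and likewise for $\beta$. So each list has two conflict graphs on $[m]$. Algorithm~\ref{alg:screen} generates lists and removes those in which it finds a conflict.

\begin{algorithm}[ht]
\caption{Screening Seed Lists by 2-hop Counts.}\label{alg:screen}
\begin{algorithmic}[1]
\STATE \textbf{Input:} $K$-bounded $m\times l$ arrays $\alpha,\beta$ with $m,l\le n$ and $K\ge1$; $\xi\in(0,1)$; $s\ge10^5$.
\STATE Set $k=\lceil 8K^4\xi^{-2}\log n\rceil$ and $M=m/(4s^4)$.
\STATE Read $k$ independent uniform columns of each array. Let $\hG_\alpha,\hG_\beta$ be the Gram matrices of the rows restricted to these columns.
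\STATE For $t\le k$, draw pools $U_t,U'_t\subseteq[l]$ at rate $\sqrt{2(\log n)/l}$. Let $\mathcal T$ consist of all seed lists with $i_t\in U_t$ and $j_t\in U'_t$ for every $t$.
\STATE Repeat $\lceil2k\log n\rceil$ times: draw $V\subseteq[m]$ at rate $100/\sqrt M$, read both arrays on the rows in $V$ and the columns in the pools, and remove from $\mathcal T$ every list with a conflict inside $V$.
\STATE \textbf{Output:} $\hG_\alpha,\hG_\beta,\mathcal T$.
\end{algorithmic}
\end{algorithm}

\paragraph{Comparing lists on a common sample.}
We compare lists through statistics of the form
\begin{equation}\label{eq:stat}
S_h(P_1,\dots,P_r)=\frac1{m_1\cdots m_r}\sum_{e_1\in[m_1]^2}\cdots\sum_{e_r\in[m_r]^2}P_1(e_1)\cdots P_r(e_r)\,h(e_1,\dots,e_r),
\end{equation}
where $r\le4$, $|h|\le1$, and each $P_t\in[0,1]^{m_t\times m_t}$ is computed from a list. One \emph{trial} draws $V_t,V'_t\subseteq[m_t]$ at rate $p_t=\min\{1,s/\sqrt{m_t}\}$ for each $t$. It then evaluates \eqref{eq:stat} with $P_t$ replaced by $p_t^{-2}P_t$ on $V_t\times V'_t$ and by zero elsewhere. All lists share the same trials.

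\paragraph{The isomorphism tester.}
For a small absolute constant $c>0$, set
\[
\delta=c\epsilon^4,\qquad\lambda=\frac{2\log n}{\delta},\qquad\xi=\frac{\delta}{2\lambda},\qquad s=\frac{16}{\delta^2},\qquad\phi(t)=e^{\lambda(t-1)}.
\]
Given $\hG_A$, let $w\in(0,\infty)^n$ minimize
\[
\frac12\sum_{x,x'}w(x)w(x')\phi(\hG_A(x,x'))-\sum_x\log w(x).
\]
Since $\hG_A(x,x)=1$, this function is at least $\sum_x(w(x)^2/2-\log w(x))$, so a minimizer exists. The first-order conditions give
\begin{equation}\label{eq:scale}
\sum_{x'}w(x)w(x')\phi(\hG_A(x,x'))=1\quad\text{for all }x,
\end{equation}
and in particular $w\le1$. Define $w'$ from $\hG_B$ in the same way, and put
\begin{align*}
P_\tau(x,y)&=w(x)w'(y)\,\phi(W_\tau(x,y))\,\one\{W_\tau(x,y)\ge1-\delta\},\\
S(P)&=\frac1{n^2}\sum_{x,y,i,j}P(x,y)P(i,j)A(x,i)B(y,j).
\end{align*}
The statistic $S$ has the form \eqref{eq:stat} with $r=2$.

\begin{algorithm}[ht]
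\caption{Testing Isomorphism.}\label{alg:test}
\begin{algorithmic}[1]
\STATE Run Algorithm~\ref{alg:screen} on $A,B$ with $K=1$ and the above $\xi,s$.
\STATE For each $\tau\in\mathcal T$, estimate $S(P_\tau)$ by the median of $\lceil16k\log n\rceil$ trials.
\STATE Accept if and only if some estimate is at least $1-6\sqrt\delta$.
\end{algorithmic}
\end{algorithm}

\paragraph{Learning the objective.}
Here we assume that $n=D^L$ for integers $D$ and $L$, with $L$ constant. Put $\Delta=D^{-5}$ and $N=2n^2$. A \emph{hypothesis} is a real positive semidefinite matrix $\Sigma$ with unit diagonal, indexed by $\{1,2\}\times[n]^2$. Its entropy is $\Ent(\Sigma/N)$, where $\Ent(\rho)=-\tr(\rho\log\rho)$. Its prediction of $[A,B]_{P,Q}$ is
\[
\ell_{P,Q}(\Sigma)=\frac1{n^2}\sum_{x,y,i,j}P(x,y)Q(i,j)\,\Sigma\bigl((1,x,i),(2,y,j)\bigr).
\]
Write $\Sigma$ as the Gram matrix of unit vectors $z_{1,x,i},z_{2,y,j}$, and define the $1$-bounded arrays
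\begin{equation}\label{eq:residual}
\alpha(x,i)=\tfrac1{\sqrt2}\bigl(A(x,i),z_{1,x,i}\bigr),\qquad
\beta(y,j)=\tfrac1{\sqrt2}\bigl(B(y,j),-z_{2,y,j}\bigr).
\end{equation}
Each entry costs one query, and
\begin{equation}\label{eq:error}
2[\alpha,\beta]_{P,Q}=[A,B]_{P,Q}-\ell_{P,Q}(\Sigma).
\end{equation}
Algorithm~\ref{alg:learn} looks for balanced $P,Q$ on which this error is noticeable. It does so with a procedure \textsc{Search}, which we construct in Lemma~\ref{lem:search}.

\begin{algorithm}[ht]
\caption{Learning the Matching Objective.}\label{alg:learn}
\begin{algorithmic}[1]
\STATE Let $\mathcal H$ be the set of all hypotheses.
\FOR{at most $\lceil8\Delta^{-2}\log N\rceil+1$ phases, while $\mathcal H\neq\emptyset$}
\STATE Let $\Sigma\in\mathcal H$ have maximum entropy, and define $\alpha,\beta$ by \eqref{eq:residual}.
\FOR{$\Delta^{-2}$ attempts}
\STATE Let $(P,Q)=\textsc{Search}(\alpha,\beta,\epsilon/2)$.
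\STATE Compute an estimate $v$ of $[A,B]_{P,Q}$ from $\Delta^{-3}$ sampled terms.
\STATE If $|v-\ell_{P,Q}(\Sigma)|\ge\Delta$, keep in $\mathcal H$ only those $\Sigma'$ with $|v-\ell_{P,Q}(\Sigma')|\le\Delta/4$, and start the next phase.
\ENDFOR
\STATE \textbf{Output} the function $\hat f(\pi)=\ell_{\Pi,\Pi}(\Sigma)$ and stop.
\ENDFOR
\end{algorithmic}
\end{algorithm}

\section{Main Results}

\begin{theorem}\label{thm:test}
There is an absolute constant $C$ such that, for every $\epsilon\in(0,1)$, a non-adaptive algorithm with $O(\epsilon^{-C}n\log^8n)$ queries has the following guarantee. With probability at least $2/3$, it accepts if $G_1$ and $G_2$ are isomorphic, and rejects if $\dist(G_1,G_2)\ge\epsilon$.
\end{theorem}

Our main theorem needs no promise on the input.

\begin{theorem}\label{thm:learn}
For all fixed $\epsilon,\gamma\in(0,1)$, there is an algorithm that makes $O_{\epsilon,\gamma}(n^{1+\gamma})$ queries to $A,B\in[-1,1]^{n\times n}$ and outputs a function $\hat f$ such that, with probability at least $2/3$,
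\[
|\hat f(\pi)-f(\pi)|\le\epsilon\quad\text{for every permutation }\pi\text{ of }[n].
\]
\end{theorem}

The function $\hat f$ can be evaluated without further queries. If $\hat\pi$ maximizes it, then $|\hat f(\hat\pi)-\max f|\le\epsilon$ and $f(\hat\pi)\ge\max f-2\epsilon$. This gives the following.

\begin{corollary}\label{cor}
With $O_{\epsilon,\gamma}(n^{1+\gamma})$ queries to two unknown graphs, one can, with probability at least $2/3$, estimate their edit distance within $\epsilon n^2$ and output a bijection whose number of edge disagreements is within $\epsilon n^2$ of the minimum.
\end{corollary}

The same holds for the best bijection in any prescribed family, such as those that respect given vertex labels.

Fischer and Matsliah \cite{FM} prove that, for some constant $\epsilon>0$, every adaptive two-sided tester for isomorphism of two unknown graphs makes $\Omega(n)$ queries. A distance estimator is in particular a tester. Hence, for small fixed $\epsilon$, Theorem~\ref{thm:test} is optimal up to logarithmic factors, and the exponent in Theorem~\ref{thm:learn} and Corollary~\ref{cor} is optimal. The constant in Theorem~\ref{thm:learn} is very large: our proof gives a tower of exponentials of height $O(1/\gamma)$.

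\section{Analysis}

We first describe the lists that survive Algorithm~\ref{alg:screen}, and then prove the two theorems. The standard facts that we use are collected in Appendix~\ref{app:prelim}.

\subsection{The Surviving Seed Lists}\label{sec:lists}

\begin{definition}
A list $\tau$ is \emph{faithful} to a matrix $Q$ if $W_\tau,\Gamma_{\alpha,\tau},\Gamma_{\beta,\tau}$ are entrywise within $\xi$ of $W_Q,\Gamma_\alpha,\Gamma_\beta$, respectively. It is \emph{admissible} if, in each of its two conflict graphs, one can delete at most $\sqrt M$ vertices so that at most $M$ edges remain.
\end{definition}

Faithful lists play the role of correct seeds. An admissible list may consist entirely of incorrect seeds.

\begin{lemma}\label{lem:screen}
Suppose that $k\le n$, and fix a balanced $l\times l$ matrix $Q$. Algorithm~\ref{alg:screen} is non-adaptive, reads $O(s^2k^2n\log^{3/2}n)$ entries in expectation, and outputs at most $n^{3k}$ lists. With probability $1-O(1/n)$:
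\begin{enumerate}
\item[(a)] $\hG_\alpha,\hG_\beta$ are entrywise within $\xi$ of $\Gamma_\alpha,\Gamma_\beta$;
\item[(b)] some $\tau\in\mathcal T$ is faithful to $Q$ and has no conflicts;
\item[(c)] every $\tau\in\mathcal T$ is admissible.
\end{enumerate}
\end{lemma}

For an admissible $\tau$, choose smallest deletion sets $Z$ for $\alpha$ and $Z'$ for $\beta$, breaking ties by a fixed rule. Let $X_1$ be the set of rows of $\alpha$ outside $Z$ that conflict with another row outside $Z$, and let $X_0=[m]\setminus(Z\cup X_1)$. Define $Y_1,Y_0$ in the same way for $\beta$.

For $P\in[0,1]^{m\times m}$, the \emph{core} $P^0$ keeps the entries in $X_0\times Y_0$ and is zero elsewhere. The matrix $P^1$ keeps the other entries in $(X_0\cup X_1)\times(Y_0\cup Y_1)$. If $\tau$ has no conflicts, then $P^0=P$. We call $P$ \emph{$\kappa$-tame} for $\tau$ if
\[
\|P^0\|\le\kappa\qquad\text{and}\qquad P^1\text{ has mass at most }m/s.
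\]
The next lemma says that trials on tame matrices measure their cores.

\begin{lemma}\label{lem:trial}
Let $\kappa\ge1$, and suppose that each $P_t$ in \eqref{eq:stat} is $\kappa$-tame for some admissible list. With probability at least $1-e^{-T/4}$, the median of $T$ trials is within $\kappa^r/\sqrt s$ of $S_h(P^0_1,\dots,P^0_r)$.
\end{lemma}

Both lemmas are proved in Appendix~\ref{app:lists}.

\subsection{Intuition and Proof of Theorem~\ref{thm:test}}

A vertex that resembles many others produces many high scores. By \eqref{eq:scale}, its weight is small enough to compensate. The following lemma shows that this compensation works for every admissible list.

\begin{lemma}\label{lem:kernel}
If $\tau$ is admissible, then $\|P^0_\tau\|\le e^\delta$ and $P_\tau$ is $2$-tame.
\end{lemma}

\begin{proof}
The matrices $\Gamma_{A,\tau},W_\tau,\Gamma_{B,\tau}$ are the blocks of the Gram matrix of the sign vectors $(A(x,i_t))_t$ and $(\chi_tB(y,j_t))_t$. By Fact~\ref{fact:matrix}, applying $\phi$ entrywise preserves positive semidefiniteness. Hence there are vectors $u_x,v_y$ with
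\begin{gather*}
\ip{u_x,u_{x'}}=w(x)w(x')\phi(\Gamma_{A,\tau}(x,x')),\qquad
\ip{v_y,v_{y'}}=w'(y)w'(y')\phi(\Gamma_{B,\tau}(y,y')),\\
\ip{u_x,v_y}=w(x)w'(y)\phi(W_\tau(x,y))\ge P_\tau(x,y).
\end{gather*}
All these inner products lie in $[0,1]$. By \eqref{eq:scale}, the sum of $\ip{u_x,u_{x'}}$ over the $x'$ not in conflict with $x$, including $x$ itself, is at most $e^{2\lambda\xi}=e^\delta$. The same holds for the $v_y$.

The Gram matrices of $(u_x)_{x\in X_0}$ and $(v_y)_{y\in Y_0}$ therefore have norm at most $e^\delta$. So does the matrix of inner products between the two families. That matrix dominates the nonnegative matrix $P^0_\tau$ entrywise, and thus $\|P^0_\tau\|\le e^\delta$.

Outside $Z$ there are at most $M$ conflicts, so $|X_1|\le2M$ and
\[
\Bigl\|\sum_{x\in X_1}u_x\Bigr\|^2\le2Me^\delta+2M\le6M,\qquad
\Bigl\|\sum_{x\in X_0\cup X_1}u_x\Bigr\|^2\le ne^\delta+2M\le3n.
\]
The same bounds hold for the $v_y$. By Cauchy--Schwarz, $P^1_\tau$ has mass at most $2\sqrt{18Mn}=\sqrt{18}\,n/s^2\le n/s$.
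\end{proof}

Given this norm bound, $S(P^0_\tau)$ can be near $1$ only if $P^0_\tau$ is nearly doubly stochastic. This leads to the following lemma, proved in Appendix~\ref{app:test}.

\begin{lemma}\label{lem:gap}
Assume conclusion (a) of Lemma~\ref{lem:screen}, and let $n\ge1/\delta$.
\begin{enumerate}
\item[(a)] If $\Pi$ is the matrix of an isomorphism and $\tau$ is faithful to $\Pi$, then $S(P^0_\tau)\ge1-5\sqrt\delta$.
\item[(b)] If $\tau$ is admissible and $S(P^0_\tau)\ge1-7\sqrt\delta$, then $\dist(G_1,G_2)=O(\delta^{1/4})$.
\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:test}]
Here $k=O(\delta^{-4}\log^3n)$. If $k>n$, we read both graphs entirely. Otherwise $n\ge k\ge\delta^{-4}$, so failure probabilities of order $1/n$ are small when $c$ is small.

Apply Lemma~\ref{lem:screen}, taking for $Q$ an isomorphism if one exists. By Lemmas~\ref{lem:trial} and~\ref{lem:kernel} and a union bound over $n^{3k}$ lists, with probability $1-O(1/n)$ every median is within $4/\sqrt s=\delta$ of $S(P^0_\tau)$. If the graphs are isomorphic, the algorithm then accepts by Lemma~\ref{lem:gap}(a). If it accepts, then $\dist(G_1,G_2)=O(c^{1/4}\epsilon)<\epsilon$ by Lemma~\ref{lem:gap}(b).

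A trial reads the sampled rows on the pool columns, the entries of $A$ in $V_1\times V_2$, and the entries of $B$ in $V'_1\times V'_2$. These positions do not depend on any answers, and their expected number is $O(skn\sqrt{\log n}+s^2n)$. The expected total is therefore
\[
O(s^2k^2n\log^{3/2}n)=O(\delta^{-12}n\log^8n).
\]
We abort if ten times this bound is exceeded, which adds at most $1/10$ to the failure probability.
\end{proof}

\subsection{Intuition and Proof of Theorem~\ref{thm:learn}}\label{sec:learn}

Without the promise of isomorphism, the correct weights of the vertices depend on the unknown matching, and the preceding argument fails. We will instead arrange that each row has at most $D$ high-scoring partners. Giving all these partners equal weight then loses only a power of $D$, and Algorithm~\ref{alg:learn} recovers this loss.

In this subsection and in Appendix~\ref{app:learn}, $n=D^L$ is sufficiently large. Implied constants may depend on $L$ and on the constants $K,\eta$ below. They are explicit, so the algorithms may use them.

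\subsubsection{Removing Large Clusters of Rows}

\begin{definition}
A family of vectors $(a_x)$ is \emph{$\theta$-diffuse} if $\|\sum_xc_xa_x\|\le\theta$ whenever $\max_x|c_x|\le1/D$ and $\sum_x|c_x|\le1$. An array is $\theta$-diffuse if its family of rows is.
\end{definition}

If $D$ rows have a large signed average, we subtract that common component from them. Either the remainders still carry a constant part of the objective, or the subtracted averages do. In the second case we continue with the averages, whose number is smaller by a factor $D$. This can happen only $2L$ times. The next lemma, proved in Appendix~\ref{app:learn}, records the outcome.

\begin{lemma}\label{lem:reduce}
Let $K\ge1$ and $\eta\in(0,1]$ be constants, and let $\alpha,\beta$ be $K$-bounded $n\times l$ arrays with $l\le n$. There is a randomized procedure \textup{\textsc{Reduce}}$(\alpha,\beta,\eta)$ that reads $\tO(n)$ entries and either gives up or returns
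\begin{itemize}
\item a number $\theta\in(0,1)$ with $\theta=\Omega(1)$, and $O(1)$-balanced $m\times n$ matrices $F,F'$ with $m\le n$;
\item $O(1)$-bounded $m\times l$ arrays $\alpha',\beta'$, each entry of which can be evaluated by reading $\tO(\Delta^{-2})$ entries of $\alpha$ or $\beta$.
\end{itemize}
If $P,Q$ are fixed balanced matrices with $[\alpha,\beta]_{P,Q}\ge\eta$, then with probability $\Omega(1)$ the procedure returns and:
\begin{enumerate}
\item[(a)] $\alpha'-F\alpha$ and $\beta'-F'\beta$ are $\Delta$-bounded;
\item[(b)] $\alpha'$ and $\beta'$ are $\theta$-diffuse, and their rows have norm at most $2$;
\item[(c)] $[\alpha',\beta']_{P',Q}\ge40\theta$ for some balanced $P'$.
\end{enumerate}
\end{lemma}

\subsubsection{Bound on the High-Scoring Pairs}

On $\theta$-diffuse arrays, we run Algorithm~\ref{alg:screen} with $\xi=\theta^2/3$ and $s=D^{10}$. To a list $\tau$ we attach the $0$--$1$ matrix
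\[
R_\tau(x,y)=\one\bigl\{|W_\tau(x,y)|\ge10\theta,\ \ \Gamma_{\alpha,\tau}(x,x)\le9,\ \ \Gamma_{\beta,\tau}(y,y)\le9\bigr\}.
\]

\begin{lemma}\label{lem:degree}
Let $\alpha,\beta$ be $\theta$-diffuse $m\times l$ arrays with row norms at most $2$, where $\theta<1$ and $\theta=\Omega(1)$. Assume conclusion (a) of Lemma~\ref{lem:screen}.
\begin{enumerate}
\item[(a)] If $\tau$ is faithful to $Q$, then $R_\tau(x,y)=1$ whenever $|W_Q(x,y)|\ge11\theta$.
\item[(b)] If $\tau$ is admissible, then $R^0_\tau$ has at most $D$ ones in each row and column, and $R_\tau$ is $D$-tame.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) holds because $\xi\le\theta$ and $4+\xi\le9$.

For (b), we claim that no $y$ has $R_\tau(x,y)=1$ for $D$ rows $x$ of which no two conflict. Otherwise put $c_x=\operatorname{sign}(W_\tau(x,y))/D$ on these rows and $c_x=0$ elsewhere. Off the diagonal, $\Gamma_{\alpha,\tau}$ and $\Gamma_\alpha$ differ on these rows by at most $3\xi$. Hence
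\[
c^\top\Gamma_{\alpha,\tau}c\le c^\top\Gamma_\alpha c+3\xi+9/D\le3\theta^2.
\]
Cauchy--Schwarz now gives the contradiction
\[
10\theta\le\sum_xc_xW_\tau(x,y)\le\bigl(c^\top\Gamma_{\alpha,\tau}c\bigr)^{1/2}\,\Gamma_{\beta,\tau}(y,y)^{1/2}\le3\sqrt3\,\theta.
\]
The claim also holds with the two arrays exchanged. This proves the degree bound on $R^0_\tau$, and hence $\|R^0_\tau\|\le D$.

To bound $R^1_\tau$, delete $Z$ and $Z'$ from the conflict graphs. List the remaining vertices as $x_1,x_2,\dots$ and $y_1,y_2,\dots$ in order of non-increasing degree. The degrees of $x_t$ and $y_t$ are at most $2M/t$. So every pair $(x_t,y_{t'})$ in the support of $R^1_\tau$ has $\min\{t,t'\}\le2M$.

Fix $t\le2M$. Any subset of $\{y_{t'}:t'\ge t\}$ of size at least $D(2M/t+1)$ contains $D$ rows without conflicts, by greedy selection. By the claim, $x_t$ has at most $4DM/t$ partners $y_{t'}$ with $t'\ge t$. The same holds with the arrays exchanged. Thus the mass of $R^1_\tau$ is at most
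\[
8DM\sum_{1\le t\le2M}\frac1t\le\frac{2Dm(1+\log n)}{s^4}\le\frac ms.\qedhere
\]
\end{proof}

\subsubsection{Finding a Matching of Noticeable Value}

\begin{lemma}\label{lem:search}
Let $\eta\in(0,1]$ be a constant, and let $\alpha,\beta$ be $1$-bounded $n\times n$ arrays. There is a procedure \textup{\textsc{Search}}$(\alpha,\beta,\eta)$ that reads $\tO(nD^{40})$ entries in expectation and returns balanced $n\times n$ matrices $\widehat P,\widehat Q$. If $[\alpha,\beta]_{P,Q}\ge\eta$ for some balanced $P,Q$, then
\[
\mathbb P\bigl\{[\alpha,\beta]_{\widehat P,\widehat Q}\ge\Delta\bigr\}\ge\Delta.
\]
\end{lemma}

\begin{proof}
Fix such $P,Q$ for the analysis. The procedure has five steps, each using fresh randomness, and we analyze each step on the event that the earlier ones succeeded. If a step cannot be carried out, or if the result is not balanced, the procedure returns zero matrices.

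\medskip\noindent\emph{Step 1: rows.}
Run \textsc{Reduce}$(\alpha,\beta,\eta)$ to obtain $\theta_1,F_1,F'_1$ and $m\times n$ arrays $\alpha_1,\beta_1$. With probability $\Omega(1)$, the conclusions of Lemma~\ref{lem:reduce} hold. Take the matrix in conclusion (c), and set to zero its entries at all pairs with $|W_Q|<11\theta_1$, where $W_Q$ refers to $\alpha_1,\beta_1$. By \eqref{eq:value}, the resulting balanced matrix $P_1$ satisfies
\[
[\alpha_1^\top,\beta_1^\top]_{Q,P_1}=[\alpha_1,\beta_1]_{P_1,Q}\ge29\theta_1.
\]

\noindent\emph{Step 2: columns.}
Run \textsc{Reduce}$(\alpha_1^\top,\beta_1^\top,\theta_1)$ to obtain $\theta_2,F_2,F'_2$ and arrays $\alpha_2^\top,\beta_2^\top$. Let $m\times l$ be the size of $\alpha_2,\beta_2$. With probability $\Omega(1)$, the conclusions of Lemma~\ref{lem:reduce} hold for the pair $(Q,P_1)$. As in Step 1, we get a balanced $Q_1$ with
\begin{equation}\label{eq:P1Q1}
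[\alpha_2,\beta_2]_{P_1,Q_1}\ge29\theta_2.
\end{equation}
It is supported on the pairs with $|W_{P_1}|\ge11\theta_2$, where $W_{P_1}$ refers to $\alpha_2^\top,\beta_2^\top$. The procedure does not know $P_1$ or $Q_1$.

\medskip\noindent\emph{Step 3: seeds.}
Run Algorithm~\ref{alg:screen} on $(\alpha_1,\beta_1)$ with $\xi=\theta_1^2/3$, and on $(\alpha_2^\top,\beta_2^\top)$ with $\xi=\theta_2^2/3$, both with $s=D^{10}$. This gives sets $\mathcal T_1,\mathcal T_2$ of lists of lengths $k_1,k_2=O(\log n)$. Apply Lemma~\ref{lem:screen} with the matrices $Q$ and $P_1$, respectively, and then Lemma~\ref{lem:degree}. With probability $1-o(1)$, all lists are admissible, and there are conflict-free lists $\tau_*\in\mathcal T_1$ and $\tau'_*\in\mathcal T_2$ with
\begin{equation}\label{eq:support}
\operatorname{supp}P_1\subseteq\operatorname{supp}R_{\tau_*},\qquad
\operatorname{supp}Q_1\subseteq\operatorname{supp}R_{\tau'_*}.
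\end{equation}

\noindent\emph{Step 4: choosing two lists.}
Let $\alpha_2,\beta_2$ be $K$-bounded, where $1\le K=O(1)$. For $e=(x,y)\in[m]^2$ and $g=(i,j)\in[l]^2$, put
\[
H(e,g)=K^{-2}\ip{\alpha_2(x,i),\beta_2(y,j)}\in[-1,1].
\]
We use the four-cycle statistic familiar from quasirandomness \cite{CGW}:
\[
\Lambda(R,R')=\frac1{m^2l^2}\sum_{e,e',g,g'}R(e)R(e')R'(g)R'(g')\,H(e,g)H(e,g')H(e',g)H(e',g').
\]
For $0$--$1$ matrices $R,R'$, let $\bar H$ be the submatrix of $H$ on $\operatorname{supp}R\times\operatorname{supp}R'$. Then
\[
\Lambda(R,R')=(ml)^{-2}\tr\bigl((\bar H\bar H^\top)^2\bigr)\ge(ml)^{-2}\|\bar H\|^4.
\]
Since $P_1,Q_1$ are balanced, $\sum_eP_1(e)^2\le m$ and $\sum_gQ_1(g)^2\le l$. So for the lists $\tau_*,\tau'_*$, \eqref{eq:P1Q1} and \eqref{eq:support} give $\|\bar H\|\ge\sqrt{ml}\,\theta_2/K^2$. Hence $\Lambda(R^0_{\tau_*},R^0_{\tau'_*})\ge\theta_2^4/K^8$.

For all $(\tau,\tau')\in\mathcal T_1\times\mathcal T_2$, estimate $\Lambda(R_\tau,R_{\tau'})$ by the median of $\lceil16(k_1+k_2)\log n\rceil$ trials. Choose a pair $(\tau,\tau')$ with the largest estimate. By Lemmas~\ref{lem:trial} and~\ref{lem:degree} and a union bound, with probability $1-o(1)$ all medians are within $D^4/\sqrt s=1/D$ of the values on the cores. The chosen pair then satisfies
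\[
\Lambda_0:=\Lambda(R^0_\tau,R^0_{\tau'})\ge\theta_2^4/K^8-2/D=\Omega(1).
\]

\noindent\emph{Step 5: extracting the matrices.}
Read in full the seed columns of the two chosen lists, and compute $R^0_\tau$ and $R^0_{\tau'}$. Choose $e'$ and $g'$ independently and uniformly from their supports, and set
\[
P_2(e)=\frac{R^0_\tau(e)H(e,g')}D,\qquad Q_2(g)=\frac{R^0_{\tau'}(g)H(e',g)H(e',g')}D.
\]
This requires one row and one column of each of $\alpha_2,\beta_2$. By Lemma~\ref{lem:degree}(b), both matrices are balanced, and the two supports have sizes at most $Dm$ and $Dl$. Therefore
\[
\mathbb E\,[\alpha_2,\beta_2]_{P_2,Q_2}=\frac{K^2}{D^2ml}\cdot\frac{m^2l^2\Lambda_0}{|\operatorname{supp}R^0_\tau|\,|\operatorname{supp}R^0_{\tau'}|}\ge\frac{K^2\Lambda_0}{D^4}.
\]
The value never exceeds $K^2$, so it is $\Omega(D^{-4})$ with probability $\Omega(D^{-4})$.

By Lemma~\ref{lem:reduce}(a), the arrays $\alpha_2,\beta_2$ are entrywise within $O(\Delta)$ of $F_1\alpha F_2^\top$ and $F'_1\beta(F'_2)^\top$. Taking adjoints,
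\[
[\alpha,\beta]_{F_1^*P_2F'_1,\ F_2^*Q_2F'_2}=[\alpha_2,\beta_2]_{P_2,Q_2}+O(\Delta).
\]
The two matrices on the left are $O(1)$-balanced. Divide them by a constant to make them balanced, and return them. Overall, the returned value is $\Omega(D^{-4})$ with probability $\Omega(D^{-4})$. Both bounds exceed $\Delta=D^{-5}$ for large $n$.

\medskip\noindent\emph{Cost.}
An entry of $\alpha_1,\beta_1,\alpha_2,\beta_2$ costs at most $\tO(\Delta^{-4})=\tO(D^{20})$ entries of $\alpha,\beta$. A trial in Step 4 reads the sampled indices against the pools, and reads $\alpha_2,\beta_2$ on products of a sampled row set and a sampled column set. So each of the five steps reads $\tO(s^2n)=\tO(nD^{20})$ array entries in expectation. The total is $\tO(nD^{40})$.
\end{proof}

\subsubsection{From Noticeable Value to Uniform Accuracy}

\begin{proof}[Proof of Theorem~\ref{thm:learn}]
Let $L=\lceil61/\gamma\rceil$. For bounded $n$ we read everything. Otherwise pad $A,B$ with zeros to size $\lceil n^{1/L}\rceil^L\le2n$. On permutations that fix the new indices, this multiplies $f$ by a known factor in $[1/4,1]$. After replacing $\epsilon$ by $\epsilon/4$, we may thus assume that $n=D^L$, and we run Algorithm~\ref{alg:learn}.

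The algorithm makes $\tO(\Delta^{-4})$ attempts in all. To compute $v$, we draw $(x,y)$ and $(i,j)$ with probabilities proportional to $|P|$ and $|Q|$. This gives an unbiased estimator of $[A,B]_{P,Q}$ with values in $[-1,1]$, and we average $\Delta^{-3}$ copies. (If $P$ or $Q$ vanishes, then $v=0$.) By Fact~\ref{fact:conc}, with probability $1-o(1)$ every $v$ is within $\Delta/4$ of its mean. We work on this event.

Let $a\in[-1,1]^N$ list the entries of $A$ and $B$, and let $\Sigma^*$ be $aa^\top$ with its diagonal raised to $1$. This hypothesis satisfies $\ell_{P,Q}(\Sigma^*)=[A,B]_{P,Q}$, so it is never removed. Hence $\mathcal H$ stays nonempty, compact and convex.

We next bound the number of updates. We have
\[
\ell_{P,Q}(\Sigma)=\tr\left(\begin{pmatrix}0&P\otimes Q\\(P\otimes Q)^\top&0\end{pmatrix}\frac\Sigma N\right),
\]
and the block matrix has norm at most $1$. Let $\Sigma,\Sigma'$ be the hypotheses of two consecutive phases, and put $\rho=\Sigma/N$ and $\rho'=\Sigma'/N$. Their predictions on the new constraint differ by at least $3\Delta/4$, so $\|\rho-\rho'\|_{\mathrm{tr}}\ge3\Delta/4$. Their midpoint was feasible when $\Sigma$ was chosen. By Fact~\ref{fact:pinsker},
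\[
\Ent(\rho)\ge\Ent\Bigl(\frac{\rho+\rho'}2\Bigr)\ge\frac{\Ent(\rho)+\Ent(\rho')}2+\frac18\|\rho-\rho'\|_{\mathrm{tr}}^2.
\]
Thus each update lowers the entropy by at least $9\Delta^2/64>\Delta^2/8$. The entropy lies in $[0,\log N]$, so the algorithm produces an output within its allotted phases.

Consider a phase in which $|\ell_{\Pi,\Pi}(\Sigma)-f(\pi)|>\epsilon$ for some $\pi$. By \eqref{eq:error}, $[\alpha,\beta]_{\pm\Pi,\Pi}\ge\epsilon/2$ for one choice of sign. By Lemma~\ref{lem:search}, each attempt finds $P,Q$ with $[A,B]_{P,Q}-\ell_{P,Q}(\Sigma)\ge2\Delta$ with probability at least $\Delta$. Such a pair causes an update when $v$ is accurate. All $\Delta^{-2}$ attempts miss with probability at most $e^{-1/\Delta}$. A union bound over the phases shows that the output is accurate for every $\pi$ with probability $1-o(1)$.

The expected number of queries is
\[
\tO(\Delta^{-4})\cdot\tO(nD^{40}+\Delta^{-3})=\tO(n^{1+60/L})=O(n^{1+\gamma}).
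\]
Aborting at ten times this bound adds at most $1/10$ to the failure probability.
\end{proof}

\section{Conclusion}

We have shown that two arbitrary graphs can be matched up to $\epsilon n^2$ edges after reading $n^{1+o(1)}$ adjacency entries, and that $\tO(n)$ non-adaptive queries suffice to test whether they are isomorphic. Neither algorithm identifies correct seeds. Each only checks that the seeds reproduce the 2-hop counts of the two inputs.

Several questions remain. We do not know whether the factor $n^{o(1)}$ in Theorem~\ref{thm:learn} can be made polylogarithmic, or whether adaptivity is needed there. The exact logarithmic factor in Theorem~\ref{thm:test} is also open, as is the extension to hypergraphs.

\appendix

\section{Preliminary Results}\label{app:prelim}

\begin{fact}[\cite{BLM}]\label{fact:conc}
Let $\bar v$ be the average of $k$ independent copies of a random variable $v$ with $|v|\le K$. If $v$ is real, then
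\[
\mathbb P\{|\bar v-\mathbb Ev|\ge t\}\le2e^{-kt^2/(2K^2)},
\]
and each one-sided bound holds without the factor $2$ in front. If $v$ takes values in a Euclidean space, then
\[
\mathbb P\{|\bar v-\mathbb Ev|\ge K/\sqrt k+t\}\le e^{-kt^2/(2K^2)}.
\]
\end{fact}
The first bound is Hoeffding's inequality. The second is the bounded differences inequality together with $\mathbb E|\bar v-\mathbb Ev|^2\le K^2/k$.

\begin{fact}[\cite{HJ}]\label{fact:matrix}
A nonnegative square matrix with row and column sums at most $1$ is entrywise dominated by a doubly stochastic matrix. A doubly stochastic matrix is a convex combination of permutation matrices. Entrywise products of positive semidefinite matrices are positive semidefinite, and hence so are entrywise exponentials.
\end{fact}

\begin{fact}[Quantum Pinsker inequality, {\cite[Chapter 5]{Wat}}]\label{fact:pinsker}
For positive semidefinite matrices $\rho,\bar\rho$ of trace $1$,
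\[
\tr\bigl(\rho(\log\rho-\log\bar\rho)\bigr)\ge\tfrac12\|\rho-\bar\rho\|_{\mathrm{tr}}^2.
\]
Applying this to $\rho$ and $\rho'$ with $\bar\rho=(\rho+\rho')/2$ and averaging gives
\[
\Ent(\bar\rho)\ge\tfrac12\Ent(\rho)+\tfrac12\Ent(\rho')+\tfrac18\|\rho-\rho'\|_{\mathrm{tr}}^2.
\]
\end{fact}

\section{Postponed Proofs for Section~\ref{sec:lists}}\label{app:lists}

\subsection{Proof of Lemma~\ref{lem:screen}}

The pools contain $O(k\sqrt{l\log n})$ columns in expectation, and each set $V$ contains at most $200s^2\sqrt m$ rows in expectation. This gives the bound on the entries read. There are at most $(2n^2)^k\le n^{3k}$ lists.

By Fact~\ref{fact:conc} and the choice of $k$, an average of $k$ independent copies of a variable bounded by $K^2$ deviates from its mean by more than $\xi$ with probability at most $2n^{-4}$. A union bound gives (a).

For (b), let $\bar Q$ be a doubly stochastic matrix that dominates $|Q|$. Independently for each $t$, draw a permutation $\sigma_t$ whose matrix has mean $\bar Q$. Given $\sigma_t$, the set $\{i\in U_t:\sigma_t(i)\in U'_t\}$ is drawn at rate $2(\log n)/l$, so it is empty with probability at most $n^{-2}$. Choose $i_t$ uniformly from this set, or from $[l]$ if it is empty. By symmetry, $i_t$ is uniform on $[l]$ given $\sigma_t$. Put $j_t=\sigma_t(i_t)$, and let $\chi_t$ be a random sign with mean $Q(i_t,j_t)/\bar Q(i_t,j_t)$.

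The triples are independent, and $(i_t,j_t)$ has law $\bar Q/l$. Hence $W_\tau,\Gamma_{\alpha,\tau},\Gamma_{\beta,\tau}$ have means $W_Q,\Gamma_\alpha,\Gamma_\beta$. With probability $1-O(1/n)$, the list $\tau$ therefore lies in the pools and is faithful. Given (a), it has no conflicts and is never removed.

For (c), condition on the estimates and the pools. Fix a list that is not admissible, and a conflict graph that shows this. We claim that a set $V$ drawn at rate $q=100/\sqrt M$ contains an edge with probability at least $0.9$. This is clear if $q\ge1$. Otherwise let $Z$ be the set of vertices of degree greater than $\sqrt M$.

\paragraph{Case 1:} $|Z|>\sqrt M$. We can couple $V$ to contain two independent sets drawn at rate $q/2$. The first contains a vertex of $Z$ with probability at least $1-e^{-50}$. The second then contains a neighbor of that vertex with probability at least $1-e^{-50}$.

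\paragraph{Case 2:} $|Z|\le\sqrt M$. Deleting $Z$ leaves $b>M$ edges, and the maximum degree is then at most $\sqrt M$. The number of these edges inside $V$ has mean $bq^2$ and variance at most $bq^2+2b\sqrt Mq^3$. By Chebyshev's inequality, it vanishes with probability at most
\[
\frac1{Mq^2}+\frac2{\sqrt Mq}<0.1.
\]

The list thus survives with probability at most $10^{-2k\log n}\le n^{-4k}$. A union bound over $n^{3k}$ lists gives (c).\qed

\subsection{Proof of Lemma~\ref{lem:trial}}

Consider one trial. The two deletion sets belonging to $P_t$ have at most $\sqrt{m_t}/s^2$ elements in total. So with probability at least $1-4/s$, every sampled set avoids the corresponding deletion set. On this event, the trial is unchanged if each $P_t$ is replaced by $P^0_t+P^1_t$. We analyze the trial with this replacement, without conditioning on the event.

Expand the product. The matrices $P^0_t$ and $P^1_t$ have masses at most $\kappa m_t$ and $m_t/s$. By independence, the terms that contain some $P^1_t$ have total expected absolute value at most
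\[
(\kappa+1/s)^r-\kappa^r\le15\kappa^r/s.
\]

For a single core $P^0$ of size $m$, sampled at rate $p$, and a fixed function $h$ with $|h|\le1$, the estimator
\[
\frac1{mp^2}\sum_{x\in V,\,y\in V'}P^0(x,y)h(x,y)
\]
is unbiased. Its variance is zero if $p=1$. Otherwise it is at most
\[
\frac{p^2\sum_{x,y}P^0(x,y)^2+p^3\|P^0\one\|_2^2+p^3\|(P^0)^\top\one\|_2^2}{m^2p^4}
\le\frac\kappa{mp^2}+\frac{2\kappa^2}{mp}\le\frac{3\kappa^2}{s^2},
\]
where $\|\cdot\|_2$ is the unnormalized Euclidean norm.

Now replace the sampled cores by the full cores, one at a time. At each replacement, condition on the other samples. The function to which the current core is applied is bounded by the product of the normalized masses of the other factors. That product has mean at most $\kappa^{r-1}$. Each replacement therefore contributes an expected absolute error of at most $\sqrt3\,\kappa^r/s$.

The total expected error is at most $22\kappa^r/s$. By Markov's inequality, the original trial errs by more than $\kappa^r/\sqrt s$ with probability at most $22/\sqrt s+4/s<0.1$. By Fact~\ref{fact:conc}, at least half of $T$ trials do so with probability at most $e^{-0.32T}$.\qed

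\section{Postponed Proofs for Theorem~\ref{thm:test}}\label{app:test}

\subsection{Proof of Lemma~\ref{lem:gap}(a)}

Identify the two vertex sets through the isomorphism. Then $A=B$ and $W_\Pi=\Gamma_A=\Gamma_B=:\Gamma$. A faithful list has no conflicts, so $P:=P_\tau=P^0_\tau$, and $\|P\|\le e^\delta$ by Lemma~\ref{lem:kernel}. Let $\mu n$ be the mass of $P$, so that $\mu\le e^\delta$.

We first bound $\mu$ from below. The matrix $W_\tau$ is entrywise within $2\xi$ of both $\hG_A$ and $\hG_B$. Using \eqref{eq:scale} for $w$ and for $w'$,
\[
\sum_{x,y}w(x)w'(y)\phi(W_\tau(x,y))\ge e^{-\delta}\max\Bigl\{\sum_y\frac{w'(y)}{w(y)},\ \sum_x\frac{w(x)}{w'(x)}\Bigr\}\ge e^{-\delta}n,
\]
because $t+1/t\ge2$. Each term with $W_\tau<1-\delta$ is at most $e^{-\lambda\delta}=n^{-2}$. Hence $\mu\ge e^{-\delta}-1/n\ge1-2\delta$.

If $P(x,y)>0$, then $\Gamma(x,y)\ge1-2\delta$, so rows $x$ and $y$ of $A$ differ in at most $\delta n$ places. As $A$ is symmetric, so do the corresponding columns. Moreover, any set of at most $\delta n$ rows or columns of $P$ carries mass at most $\|P\|\sqrt{\delta n\cdot n}\le e^\delta\sqrt\delta\,n$. Finally,
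\[
A(x,i)A(y,j)\ge1-2\cdot\one\{A(x,i)\ne A(y,i)\}-2\cdot\one\{A(y,i)\ne A(y,j)\}.
\]
Multiply by $P(x,y)P(i,j)/n^2$ and sum, holding $(x,y)$ fixed for the first indicator and $(i,j)$ fixed for the second. For small $\delta$ we obtain
\[
S(P)\ge\mu^2-4\mu e^\delta\sqrt\delta\ge1-5\sqrt\delta.
\]
This proves part (a).\qed

\subsection{Proof of Lemma~\ref{lem:gap}(b)}

Let $P=P^0_\tau$ have mass $\mu n$. Since $\mu^2\ge S(P)$, we have $\mu\ge1-7\sqrt\delta$. By Lemma~\ref{lem:kernel},
\[
\|P\one-\one\|_2^2\le(e^{2\delta}-2\mu+1)n=O(\sqrt\delta)\,n.
\]
So the row sums of $P$ differ from $1$ by $O(\delta^{1/4})n$ in total, and the same holds for the column sums. Scale down the rows whose sum exceeds $1$, and then the columns whose sum exceeds $1$. This removes mass $O(\delta^{1/4})n$. By Fact~\ref{fact:matrix}, the result is dominated by a doubly stochastic matrix $\bar P$. It follows that
\[
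\sum_{x,y}|\bar P(x,y)-P(x,y)|=O(\delta^{1/4})\,n,\qquad S(\bar P)\ge1-O(\delta^{1/4}).
\]

Draw independent permutations $\pi,\sigma$ whose matrices have mean $\bar P$, and independent uniform $x,i\in[n]$. Then
\begin{equation}\label{eq:twoperm}
\mathbb P\{A(x,i)\ne B(\pi(x),\sigma(i))\}=\frac{1-S(\bar P)}2=O(\delta^{1/4}).
\end{equation}
It remains to replace $\sigma$ by $\pi$.

With probability $1-O(\delta^{1/4})$, both $(i,\pi(i))$ and $(i,\sigma(i))$ lie in the support of $P$. In that case both pairs have witness score at least $1-\delta$. The triangle inequality for Hamming distance gives $\Gamma_{B,\tau}(\pi(i),\sigma(i))\ge1-2\delta$. The two vertices lie in $Y_0$ and so are not in conflict. Hence
\[
\Gamma_B(\pi(i),\sigma(i))\ge1-2\delta-3\xi\ge1-4\delta,
\]
and columns $\pi(i)$ and $\sigma(i)$ of $B$ differ in at most $2\delta n$ places.

Given $(\pi,\sigma,i)$, the vertex $\pi(x)$ is uniform. Together with \eqref{eq:twoperm}, this gives
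\[
2\dist(G_1,G_2)\le\mathbb P\{A(x,i)\ne B(\pi(x),\pi(i))\}=O(\delta^{1/4}).
\]
This proves part (b).\qed

\section{Postponed Proofs for Theorem~\ref{thm:learn}}\label{app:learn}

\subsection{A Decomposition of a Family of Vectors}

\begin{lemma}\label{lem:split}
Let $\vartheta\in[1/D,1)$ and $T=\lceil\vartheta^{-5}\rceil$. Let $m$ be a power of $D$, and let $a=(a_x)_{x\in[m]}$ be vectors of norm at most $1$. From $a$ one can compute a decomposition of the $m\times m$ identity matrix,
\[
I=J+E+\sum_tC_tF_t,
\]
with at most $T$ terms in the sum, such that:
\begin{enumerate}
\item[(a)] each $F_t$ has $m/D$ rows, and all of $J,E,C_t,F_t$ are $2^T$-balanced;
\item[(b)] $Ja$ is $\vartheta$-diffuse, and its vectors have norm at most $1$;
\item[(c)] the vectors of $Ea$ have average norm at most $\vartheta$.
\end{enumerate}
If $m=1$, the sum is empty.
\end{lemma}

\begin{proof}
If $m=1$, take $J=I$ and $E=0$. Otherwise start with $J_0=I$. At the beginning of round $t$, the vectors of $r=J_{t-1}a$ have norm at most $1$. Call $c\in\{0,\pm1/D\}^m$ a \emph{block} if it has at most $D$ nonzero entries and $\|\sum_xc_xr_x\|>\vartheta$. Greedily choose blocks with disjoint supports, until $m/D$ have been chosen or none can be added.

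Suppose first that fewer than $\vartheta m/D$ blocks are chosen. Then we stop. Let $E$ keep the rows of $J_{t-1}$ indexed by the supports of these blocks, and let $J=J_{t-1}-E$. Fewer than $\vartheta m$ rows are kept, which gives (c).

Every extreme point of $\{c:\max_x|c_x|\le1/D,\ \sum_x|c_x|\le1\}$ has $D$ entries equal to $\pm1/D$ and all others zero. Its restriction to the uncovered indices is not a block, by maximality. Convexity of the norm now gives (b).

Suppose next that at least $\vartheta m/D$ blocks are chosen. Let $\Xi_t$ be the $(m/D)\times m$ matrix whose rows are the chosen blocks, padded with zero rows. Put $F_t=\Xi_tJ_{t-1}$ and $g=F_ta=\Xi_tr$, so that $\|g_u\|\le1$ for all $u$. Set
\[
C_t(x,u)=\ip{r_x,g_u}\,\one\{\Xi_t(u,x)\ne0\},\qquad
J_t=J_{t-1}-C_tF_t=(I-C_t\Xi_t)J_{t-1}.
\]
The supports are disjoint, so $\Xi_t$ and $C_t$ are balanced. By induction, $J_t$ is $2^t$-balanced.

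For $x$ in the support of block $u$,
\[
\|r_x-\ip{r_x,g_u}g_u\|^2\le\|r_x\|^2-\ip{r_x,g_u}^2,
\]
and the other vectors are unchanged. In particular, no norm increases. For each chosen block $u$, Cauchy--Schwarz gives
\[
\vartheta^2<\|g_u\|^2=\sum_x\Xi_t(u,x)\ip{r_x,g_u}\le D^{-1/2}\Bigl(\sum_xC_t(x,u)^2\Bigr)^{1/2}.
\]
So the round lowers $\sum_x\|r_x\|^2$ by at least $(\vartheta m/D)\cdot D\vartheta^4=\vartheta^5m$. There are thus at most $T$ such rounds, which gives (a).
\end{proof}

\subsection{Proof of Lemma~\ref{lem:reduce}}

We may assume that $K=1$. Indeed, we can divide both arrays by $K$ and $\eta$ by $K^2$, and absorb the factor $1/K$ into the final matrices $F,F'$.

\paragraph{Sampled columns.}
Read $\lceil\log^2n\rceil$ independent uniform columns of each array. By Fact~\ref{fact:conc}, with probability $1-o(1)$ the Gram matrices of the rows on these columns are entrywise within $(\log n)^{-1/4}$ of $\Gamma_\alpha,\Gamma_\beta$. Assume this. Then every linear combination of rows whose coefficients have absolute sum $O(1)$ has the same norm, up to $o(1)$, on the sampled columns as on all columns. This includes combinations that depend on the sample.

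\paragraph{The procedure.}
A \emph{state} consists of a number $\eta>0$ and balanced matrices $\Phi,\Phi'$ of sizes $m\times n$ and $m'\times n$, where $m,m'$ are powers of $D$. Write $a=\Phi\alpha$ and $b=\Phi'\beta$. These arrays are $1$-bounded. Call the state \emph{good} if $[a,b]_{P,Q}\ge\eta$ for some balanced $m\times m'$ matrix $P$, where $Q$ is the matrix in the lemma. The initial state has $\Phi=\Phi'=I$ and the given $\eta$, so it is good.

In a given state, set $\vartheta=\eta/200$ and $T=\lceil\vartheta^{-5}\rceil$. Apply Lemma~\ref{lem:split} to the rows of $a$ and of $b$ on the sampled columns, obtaining
\[
I=J+E+\sum_tC_tF_t,\qquad I=J'+E'+\sum_tC'_tF'_t.
\]
Choose uniformly among the following options, of which there are at most $2T+1$:
\begin{itemize}
\item stop;
\item for some $t$, replace $\Phi$ by $2^{-T}F_t\Phi$;
\item for some $t$, replace $\Phi'$ by $2^{-T}F'_t\Phi'$.
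\end{itemize}
After a replacement, change $\eta$ to $8^{-T-1}\eta/T$ and repeat.

Each replacement divides $mm'$ by $D$, so there are at most $2L$ of them. Consequently $\eta,\vartheta,T$ range over fixed finite sets of constants. In particular $\vartheta\ge1/D$, and conclusions (b) and (c) of Lemma~\ref{lem:split} hold for the full rows up to $o(1)$.

\paragraph{Some option makes progress.}
Consider a good state with its matrix $P$, and omit the subscripts $P,Q$. Then
\begin{equation}\label{eq:expand}
[a,b]=[Ja,J'b]+[Ea,b]+[Ja,E'b]+\sum_t[C_tF_ta,b]+\sum_t[Ja,C'_tF'_tb].
\end{equation}
Multiplication by $Q^\top$ does not increase row norms. Since $P$ is balanced, $|[Ea,b]|$ and $|[Ja,E'b]|$ are each at most $\vartheta+o(1)$. Hence either
\begin{equation}\label{eq:stop}
[Ja,J'b]\ge\eta/2=100\vartheta,
\end{equation}
or some term in the last two sums of \eqref{eq:expand} is at least $\eta/(8T)$. These terms can be rewritten as
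\[
[C_tF_ta,b]_{P,Q}=[F_ta,b]_{C_t^*P,\,Q},\qquad
[Ja,C'_tF'_tb]_{P,Q}=[a,F'_tb]_{J^*PC'_t,\,Q}.
\]
Making the matrices on the right balanced costs a factor of at most $8^T$. So in the second case, the corresponding replacement leads to a good state.

There are at most $2L+1$ choices, each among $O(1)$ options. With probability $\Omega(1)$, the procedure therefore stops in a state where \eqref{eq:stop} holds. Assume that it does.

\paragraph{The two sizes agree.}
Suppose that $m<m'$. Then $m/m'\le1/D$, so every row of $P$ has absolute sum at most $1$ and entries of absolute value at most $1/D$. Since $J'b$ is $(\vartheta+o(1))$-diffuse, every row of $PJ'b$ has norm at most $\vartheta+o(1)$. Hence $[Ja,J'b]\le\vartheta+o(1)$, contradicting \eqref{eq:stop}. The case $m'<m$ is excluded in the same way using $P^*Ja$. Thus $m=m'$. The procedure gives up whenever it stops with $m\ne m'$.

\paragraph{The output.}
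Return $\theta=2\vartheta$, $F=J\Phi$ and $F'=J'\Phi'$. For each position $(u,i)$, draw $\lceil\Delta^{-2}\log^2n\rceil$ independent indices $x$ with probabilities proportional to $|F(u,x)|$. Let $\alpha'(u,i)$ be the average of
\[
\Bigl(\sum_{x'}|F(u,x')|\Bigr)\operatorname{sign}(F(u,x))\,\alpha(x,i)
\]
over these indices, or zero if row $u$ of $F$ vanishes. Define $\beta'$ from $F'$ and $\beta$ in the same way. All indices are drawn now, which takes no queries. So $\alpha',\beta'$ are fixed $O(1)$-bounded arrays whose entries are evaluated on demand.

The mean of $\alpha'$ is $F\alpha=Ja$, and the mean of $\beta'$ is $F'\beta=J'b$. By Fact~\ref{fact:conc} and a union bound, (a) holds with probability $1-o(1)$. Since $\Delta=o(1)$, the arrays $\alpha',\beta'$ are then $(\vartheta+o(1))$-diffuse with row norms at most $1+o(1)$, which gives (b). Finally, \eqref{eq:stop} gives $[\alpha',\beta']_{P,Q}\ge50\theta-o(1)\ge40\theta$, which is (c).\qed

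\end{document}
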